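# The growth rate conjecture and unavoidable minors for general matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Geelen's Growth Rate Conjecture: in a minor-closed class of matroids that excludes a uniform matroid, the covering number grows linearly, quadratically or exponentially with the rank. We also prove that a matroid whose cocircuits all have large rank has $U_{n,2n}$, $M(K_n)$, $B(K_n)$ or one of their duals as a minor. This settles a conjecture of Geelen, Gerards and Whittle on highly connected matroids, and the conjectures of Davies, Hatzel, Knauer, McCarty and Ueckerdt on matroids of large girth. The main new tool is a linear bound on the number of maximal round flats. No representability is assumed.

## 1. Introduction

We write $M(G)$ and $B(G)$ for the cycle matroid and the bicircular matroid of a graph $G$. The *covering number* $\tau_a(M)$ is the least number of sets of rank at most $a$ that cover the nonloops of $M$.

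### Previous results

**Density.** The Growth Rate Theorem of Geelen, Kabell, Kung and Whittle [6, 7, 10] determines the order of growth of $\tau_1$ in every minor-closed class that excludes a line. In 2008, Geelen [2] conjectured an extension to classes that exclude any uniform matroid; see [12, Conjecture 1.2]. Geelen and Nelson [8] and Nelson [12] proved that $\tau_a$ is either polynomially bounded or exponential. To our knowledge, the linear and quadratic parts remained open for every $a\ge2$.

**Connectivity.** Geelen, Gerards and Whittle [4] conjectured a list of unavoidable minors for highly vertically connected matroids; see [9, Conjecture 1.5]. The case of a fixed finite field is stated in [4, Theorem 3.2].

**Girth.** Davies, Hatzel, Knauer, McCarty and Ueckerdt [1] proved that a cosimple $\mathrm{GF}(q)$-representable matroid of large girth has an $M(K_t)$- or $M(K_t)^*$-minor. They made three conjectures for general matroids [1, Conjectures 6–8].

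### New results

Our first theorem is Geelen's conjecture in full.

**Theorem 1.** *Let $a\ge1$ and let $\mathcal M$ be a minor-closed class of matroids. There is a constant $c$ such that one of the following holds.*

1. *$\tau_a(M)\le c\,r(M)$ for all $M\in\mathcal M$.*
2. *$\tau_a(M)\le c\,r(M)^2$ for all $M\in\mathcal M$, and $\mathcal M$ contains all graphic matroids or all bicircular matroids.*
3. *For some prime power $q$, $\tau_a(M)\le c\,q^{r(M)}$ for all $M\in\mathcal M$, and $\mathcal M$ contains all $\mathrm{GF}(q)$-representable matroids.*
4. *$\mathcal M$ contains all uniform matroids of rank $a+1$.*

**Theorem 2.** *For every $n$ there is $k$ such that every matroid of positive rank has either a cocircuit of rank less than $k$, or a minor isomorphic to*
$$U_{n,2n},\quad M(K_n),\quad M(K_n)^*,\quad B(K_n)\quad\text{or}\quad B(K_n)^*.$$

**Corollary 3.**

(a) *For every $n$ there is $k$ such that every vertically $k$-connected matroid of rank at least $k$ has one of the five minors in Theorem 2.*

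(b) *For every $t$ there is $g$ such that every nonempty cosimple matroid of girth at least $g$ has a $U_{t,t+2}$-, $M(K_t)$-, $M(K_t)^*$- or $B(K_t)$-minor.*

Part (a) is the conjecture of Geelen, Gerards and Whittle. We make the rank hypothesis explicit because a long line has no vertical separations at all. Part (b) is [1, Conjecture 8], which implies the other two conjectures of [1].

A matroid is *round* if it is not the union of two proper flats, or equivalently if it has no two disjoint cocircuits. Let $\mathcal C_k$ be the class of matroids with no round minor of rank greater than $k$. Let $\mathcal R(M)$ be the set of maximal round flats of $M$ of positive rank. The results above rest on the next two theorems.

**Theorem 4.** *For every $k$ there is an integer $c_k\ge1$ such that $|\mathcal R(M)|\le c_k\,r(M)$ for all $M\in\mathcal C_k$.*

**Theorem 5.** *For every $k$ there is $c$ such that every $M\in\mathcal C_k$ with $r(M^*)>0$ has a circuit of size at most $c\,|E(M)|/r(M^*)$.*

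The matroids $M(K_m)^*$ show that Theorem 5 is sharp up to the constant.

## 2. Preliminaries

We follow Oxley [13], except that contracted elements are kept as loops. Thus the flats of $M/Z$ are the flats of $M$ containing $Z$. We write $X+e$ for $X\cup\{e\}$, and $r(X/Z)$ for the rank of $X$ in $M/Z$.

Besides Ramsey's theorem and the sunflower lemma, we use the following results.

**(A)** [5, Theorem 1.1] For every $n$ there is $k$ such that every matroid with no $U_{n,2n}$-, $M(K_n)$- or $B(K_n)$-minor lies in $\mathcal C_k$.

**(B)** ([5]; see [12, Theorem 2.1]) Let $1\le a<b$ and $\beta=\binom{b-1}{a}$. If $M$ has no $U_{a+1,b}$-minor and $r(M)>a$, then $\tau_a(M)\le\beta^{r(M)-a}$.

**(C)** [12, Theorem 1.1] If outcomes 3 and 4 of Theorem 1 fail for a minor-closed class $\mathcal M$, then $\tau_a$ is bounded on $\mathcal M$ by a polynomial in the rank.

A *$t$-clique* is a matroid consisting of a basis $V$ of size $t$ and, for each pair $u,v\in V$, one further element $z_{uv}$ such that $\{u,v,z_{uv}\}$ is a circuit. We call $V$ its *frame* and $z_{uv}$ an *edge* with *ends* $u,v$.

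**(D)** [9, Theorem 1.2] For all $s,n\ge2$ there is $\ell$ with the following property. Suppose $M$ has a spanning clique restriction with frame $V$, no $U_{s,2s}$-minor, and no rank-$n$ projective geometry minor. Then at most $\ell$ elementary lifts and projections turn $M$ into a matroid $\widehat M$ with basis $V$ in which each element is spanned by at most two elements of $V$. In particular, $|r_M(X)-r_{\widehat M}(X)|\le\ell$ for all $X$.

**(E)** (Tutte's linking theorem, in the form proved in [3].) Let $X,Y$ be disjoint subsets of $E=E(M)$. Then $M$ has a minor $N$ on $X\cup Y$ with $N|X=M|X$, $N|Y=M|Y$ and
$$r(X)+r(Y)-r(N)=\min_{X\subseteq A\subseteq E-Y}\big(r(A)+r(E-A)-r(M)\big).$$

### Round sets

A set $X$ is *round* if $M|X$ is round. Equivalently, whenever two flats cover $X$, one of them contains $X$. Sets of rank at most one are round. The closure of a round set is round, and a round set stays round in every contraction. If $r(M)>0$, every round set lies in a member of $\mathcal R(M)$, so $\mathcal R(M)$ covers $E(M)$.

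**Lemma 6.**

(i) *If $X$ is round and not contained in the flat $A$, then $X-A$ spans $X$.*

(ii) *A flat of rank $m$ contains at most $2^m$ members of $\mathcal R(M)$.*

(iii) *A round set $X$ of rank $m$ is spanned by a round subset of size at most $4^m$.*

*Proof.* For (i), cover $X$ by $A$ and $\operatorname{cl}(X-A)$.

For (ii), use induction on $m$. A round flat contains at most one member. Any other flat is the union of two smaller flats, and each member inside it lies in one of the two.

For (iii), build a binary tree with root $(\emptyset,\emptyset)$. Label each node $(I,J)$ with $|I|,|J|<m$ by some $x\in X-(\operatorname{cl}(I)\cup\operatorname{cl}(J))$, and give it children $(I+x,J)$ and $(I,J+x)$. There are at most $4^m$ labels. If flats $A,A'$ cover the labels, we can walk to a leaf while keeping $I\subseteq A$ and $J\subseteq A'$. Hence $A$ or $A'$ contains $X$. So the labels form a round set spanning $X$. ∎

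**Lemma 7.** *Let $s,h\ge1$ and $0<\varepsilon\le1$, and put $\Delta=\Delta(s,h,\varepsilon)=\lceil(2s/\varepsilon)^h\rceil$. Let $\mathcal A$ be an indexed family of sets of rank at most $s$. Call an element* popular *if it is spanned by each of $\Delta$ pairwise disjoint subfamilies of $\mathcal A$ of size at most $h$. Then the set of popular elements has rank at most $\varepsilon|\mathcal A|$.*

*Proof.* Sample the members of $\mathcal A$ independently with probability $q=\varepsilon/(2s)$. The sample has expected rank at most $\varepsilon|\mathcal A|/2$. It spans a given popular element with probability at least $1-(1-q^h)^\Delta\ge1/2$. Apply this to a basis of the set of popular elements. ∎

## 3. Counting round flats

We prove Theorem 4 by induction on $k$. Matroids in $\mathcal C_0$ have rank zero, so take $c_0=1$. Fix $k\ge1$ and put $t=2k^2c_{k-1}+1$. This induction is used only in the next lemma.

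**Lemma 8.** *Let $H$ be a hyperplane of $M\in\mathcal C_k$. There is no independent $2t$-set $I=\{x_1,\dots,x_t,y_1,\dots,y_t\}$ disjoint from $H$ such that, for all $i,l$, some round set $F_{il}\subseteq H$ satisfies $y_l\in\operatorname{cl}(F_{il}+x_i)$.*

*Proof.* Suppose there is. Extend $I$ to a basis using elements of $H$, and contract these elements. So we may assume that $I$ is a basis.

We claim that $M|H\in\mathcal C_{k-1}$. Otherwise we can contract a subset of $H$ so that $H$ becomes round of rank $k$. If two proper flats cover the resulting matroid, then one of them is $H$. The other contains the spanning set $I$, which is impossible. So we have a round minor of rank $k+1$, a contradiction.

Hence $|\mathcal R(M|H)|\le2tc_{k-1}$. For $Q\in\mathcal R(M|H)$, form the bipartite graph on $I$ whose edges are the pairs $x_iy_l$ with $F_{il}\subseteq Q$. Each component has rank one in $M/Q$, and $r(M/Q)\ge2t-k$. So the graph has at most $2k$ nonisolated vertices, and at most $k^2$ edges. Every pair $x_iy_l$ occurs for some $Q$. Thus $t^2\le2tc_{k-1}k^2$, a contradiction. ∎

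Give a flat $G$ the weight $2^{(k+1)r(G)}$, and put $W=2^{(k+1)k}$. Let $\Phi_j(M)$ be the total weight of the members of $\mathcal R(M)$ of rank at least $j$. We show by downward induction on $j$ that $\Phi_j(M)=O(r(M))$ on $\mathcal C_k$. The case $j=1$ gives Theorem 4.

We have $\Phi_{k+1}=0$. Let $1\le j\le k$, and suppose that $\Phi_{j+1}(M)\le K\,r(M)$ on $\mathcal C_k$, where $K\ge1$. Let $c$ be sufficiently large, and put $d=c/(2W)$. **Every other constant in this section is independent of $c$.**

Suppose that $M\in\mathcal C_k$ has least rank $r$ subject to $\Phi_j(M)>cr$. Let $\mathcal G$ and $\mathcal F$ consist of the members of $\mathcal R(M)$ of rank at least $j$ and at least $j+1$, respectively. By minimality,

$$\text{the members of $\mathcal G$ inside a proper flat $A$ have total weight at most } c\,r(A).\tag{1}$$

Since $c\ge W$, the matroid $M$ is not round. Applying (1) to two proper flats that cover $M$ gives
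$$|\mathcal G|\le\Phi_j(M)\le2cr=4Wdr.$$
Also $|\mathcal F|\le Kr$.

### Step 1. The effect of one contraction

Say that $G\in\mathcal G$ is *attached to $e$ via $F\in\mathcal F$* if $G\ne F$ and $G\subseteq\operatorname{cl}(F+e)$. In that case $G\not\subseteq F$, so $e\in\operatorname{cl}(F\cup G)$.

**Claim 1.** *Every nonloop $e$ lies in at least $d$ members of $\mathcal G$, or has at least $d$ members attached to it.*

*Proof.* Let $\mathcal G'$ consist of the members of $\mathcal G$ that neither contain $e$ nor are attached to $e$. It suffices to show that $\mathcal G'$ has weight at most $\Phi_j(M/e)$. Indeed, $\Phi_j(M/e)\le c(r-1)$, so this gives $|\mathcal G-\mathcal G'|>c/W=2d$.

Each member of $\mathcal G'$ is round in $M/e$ and has the same rank there. So it lies in some $Q\in\mathcal R(M/e)$ of rank $i\ge j$ in $M/e$. Such a $Q$ contains at most $2^{k+1}$ members of $\mathcal G'$. If there is only one, or if all have rank less than $i$, then their total weight is at most $2^{(k+1)i}$, as required.

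Otherwise $Q$ contains distinct $F,G\in\mathcal G'$ with $r(F)=i$, so $Q=\operatorname{cl}(F+e)$. Since $G$ is not attached to $e$, we have $i=j$. Thus $F$ and $G$ are round hyperplanes of $M|Q$. Two proper flats of $M|Q$ covering $Q$ would have to be $F$ and $G$, and these both miss $e$. So $Q$ is round in $M$, contrary to the maximality of $F$. ∎

The last paragraph is the merging argument of Geelen and Whittle [10]. The new difficulty is that a contraction can also absorb small round flats into larger ones. The next step handles this.

### Step 2. Covering most of the matroid

Put
$$h=4^k,\qquad \eta=\frac1{40h},\qquad p=\frac1{40kK},\qquad \gamma=\frac p{2^{k+2}},\qquad s=\left\lceil\frac{320Wt}\gamma\right\rceil .$$
For each $G\in\mathcal G$, fix a round subset $X_G$ that spans $G$ and has size at most $h$.

**Claim 2.** *For a constant $L\ge1$, there are a flat $Z$ of rank at most $r/4$ and a family $\mathcal A$ of at most $Lr$ sets of rank at most $s$, such that the members $G\in\mathcal G$ with $X_G\not\subseteq Z\cup\bigcup\mathcal A$ have total weight at most $cr/4$.*

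*Proof.* Sample the members of $\mathcal F$ independently with probability $p$, and let $Z_0$ be the flat they span. Then $\mathbb E\,r(Z_0)\le r/40$.

A *cell* is a flat $D=\operatorname{cl}(Z_0+e)$ with $e\notin Z_0$. Let $\mathcal G_D$ consist of the members of $\mathcal G$ contained in $D$ but not in $Z_0$. These families are pairwise disjoint. Call $D$ *large* if $|\mathcal G_D|>160Wd$, and *small* otherwise. There are at most $r/40$ large cells. Let $Z$ be the flat spanned by $Z_0$ and the large cells, so that $\mathbb E\,r(Z)\le r/20$.

A *neighbour* of $e\in D-Z_0$ is a member of $\mathcal G$ attached to $e$ via a sampled flat. Every neighbour of $e$ lies in $\mathcal G_D$. Call $e$ *rich* if it has at least $\gamma d$ neighbours. At most $4Wr/\gamma$ cells contain a rich element.

We show that the rich elements of a small cell $D$ have rank less than $s$. Otherwise take $s$ independent rich elements of $D$. They lie in at least $s\gamma d$ element–neighbour pairs. The members of $\mathcal G_D$ that neighbour fewer than $t$ of them account for at most $160Wdt\le s\gamma d/2$ pairs. So at least $\gamma d/2$ members neighbour at least $t$ of them. Hence some $t$ of them, say $x_1,\dots,x_t$, have at least $\gamma d/2^{s+1}$ common neighbours. This exceeds $4^t$ because $c$ is large.

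Now choose $y_1,\dots,y_t$ in turn. By Lemma 6(ii), some common neighbour $G$ is not contained in $\operatorname{cl}(\{x_1,\dots,x_t,y_1,\dots,y_{l-1}\})$. By Lemma 6(i), we can choose $y_l\in G-Z_0$ outside this flat. The resulting $2t$ elements contradict Lemma 8 for $M|D$ and its hyperplane $Z_0$.

Let $\mathcal A$ consist of:

- the set of rich elements of each small cell that has any;
- a random subfamily of $\mathcal G$, with members chosen independently with probability $1/(\eta d)$.

All these sets have rank at most $s$. Moreover $\mathbb E|\mathcal A|\le Lr/5$, where $L=20W(1/\gamma+1/\eta)$.

Each element $e$ lies in $Z\cup\bigcup\mathcal A$ with probability at least $1-\eta$. This is clear for loops, and for elements lying in at least $d$ members of $\mathcal G$. In the remaining case, at least $d$ members are attached to $e$. At most $2^{k+1}$ are attached via any one flat, so at least $d/2^{k+1}$ are attached via distinct flats. Since $c$ is large, with probability at least $1-\eta$ we sample at least $\gamma d$ of these flats. Then $e$ is rich or lies in $Z_0$, so it is covered.

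The expected total weight of the members $G$ with $X_G$ not covered is therefore at most $h\eta\cdot2cr=cr/20$. By Markov's inequality, each of the three required bounds fails with probability at most $1/5$. ∎

### Step 3. Counting the covered flats

Fix $Z$ and $\mathcal A$ as in Claim 2. Apply Lemma 7 to $\mathcal A$ in $M/Z$, with $\Delta=\Delta(s,sh,1/(4L))$. Let $Z'$ be the flat spanned by $Z$ and the popular elements. Then $r(Z')\le r/2$. Put
$$\mathcal H=\Big\{G\in\mathcal G:\ X_G\subseteq Z\cup\textstyle\bigcup\mathcal A,\ \ G\not\subseteq Z'\Big\}.$$

**Claim 3.** *$|\mathcal H|\le L'|\mathcal A|$ for a constant $L'$.*

*Proof.* For each $G\in\mathcal H$, choose an element $x_G\in X_G-Z'$, and a subfamily $\mathcal A_G\subseteq\mathcal A$ of size at most $h$ that covers $X_G-Z$. By Lemma 6(i), $\mathcal A_G$ spans $G$. So any one subfamily equals $\mathcal A_G$ for at most $2^{sh}$ members $G$.

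Suppose that some $A\in\mathcal A$ contains $x_G$ for more than $L'$ members $G$, where $L'$ is large. By the sunflower lemma, there are $s\Delta+1+2^{sh}$ of these members whose families $\mathcal A_G$ pairwise intersect in the same family $\mathcal K$. Discard the at most $2^{sh}$ members spanned by $\mathcal K$.

For each remaining $G$, the round set $X_G$ is covered by the two flats
$$\operatorname{cl}\Big(\bigcup\mathcal K\Big)\quad\text{and}\quad\operatorname{cl}\Big(Z\cup\bigcup(\mathcal A_G-\mathcal K)\Big).$$
It must lie in the second. So $\mathcal A_G-\mathcal K$ spans $x_G$ in $M/Z$, and these subfamilies are pairwise disjoint.

The remaining elements $x_G$, listed with repetition, number at least $s\Delta+1$ and have rank at most $s$. Remove a basis of the current list $\Delta$ times. Some entry survives, and it is spanned by each of the $\Delta$ removed bases. It is therefore popular, contrary to $x_G\notin Z'$. ∎

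Claim 2, statement (1) applied to $Z'$, and Claim 3 now give
$$cr<\Phi_j(M)\le \frac{cr}4+\frac{cr}2+WLL'r.$$
This is false for $c>4WLL'$. Theorem 4 follows. ∎

Together with (A) and (B), it gives the linear part of Geelen's conjecture.

**Corollary 9.** *For all $1\le a<b$ and $n$ there is $c$ such that every matroid $M$ with no $U_{a+1,b}$-, $M(K_n)$- or $B(K_n)$-minor satisfies $\tau_a(M)\le c\,r(M)$.*

## 4. Girth and connectivity

The proof in [1] applies Haussler's packing lemma [11] to a matrix representation. We adapt the resampling idea behind that lemma to abstract matroids. The next lemma replaces the usual bound on the density of unit-distance graphs. Throughout this section $k\ge1$.

Fix $P\subseteq E(M)$. A *petal* for a nonloop $b$ is a set $F+f\subseteq P$ that spans $b$, where $F$ is round. We allow $f\in F$. Let $\nu(b)$ be the largest number of pairwise disjoint petals for $b$.

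**Lemma 10.** *There is $C=C(k)\ge1$ such that $\sum_{b\in B}\nu(b)\le C|P|$ for every $M\in\mathcal C_k$, every $P\subseteq E(M)$ and every independent set $B$.*

*Proof.* We may assume that $P$ has no loops and that each petal is written with $F\ne\emptyset$.

Put $L=\Delta(k,1,1/(2c_k))$. By Theorem 4 and Lemma 7, every nonempty loopless $N\in\mathcal C_k$ has an element lying in fewer than $L$ members of $\mathcal R(N)$. Repeatedly remove such an element from $M|P$. This orders $P$ and produces a set $V$ of at most $L|P|$ pairs $v=(x_v,G_v)$, with $G_v$ round, having the following property. For each nonempty round $F\subseteq P$, there is $v\in V$ such that $x_v$ is the first element of $F$ and $F\subseteq G_v$.

For each $b\in B$, take $\nu(b)$ disjoint petals. Record each petal $F+f$ as a triple $(b,f,v)$, with $v$ chosen for $F$ as above. Then $b\in\operatorname{cl}(G_v+f)$. Distinct triples with the same $f$, or with the same $v$, have different $b$. Discard the at most $k|V|$ triples with $b\in\operatorname{cl}(G_v)$. The others also satisfy $f\in\operatorname{cl}(G_v+b)$.

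A *bundle* is a nonempty set $\{(b_i,f_i,v):i\in J\}$ of at most $k+1$ triples with a common $v$, such that
$$b_i\in\operatorname{cl}\big(\{f_l:l\in J\}\cup\{b_l:l\in J-i\}\big)\quad\text{for every }i\in J.$$
Any $k+1$ triples with a common $v$ contain a bundle. Otherwise, by repeatedly removing a violating triple and reversing the order, we can number them so that
$$b_i\notin\operatorname{cl}(\{f_1,\dots,f_i,b_1,\dots,b_{i-1}\})\quad\text{for all }i.$$
Then $r(G_v/\{f_1,b_1,\dots,f_i,b_i\})$ drops at each of $k+1$ steps, although $r(G_v)\le k$.

So all but at most $k|V|$ of the remaining triples can be partitioned into bundles. Put
$$\varepsilon=\frac1{2(c_k+1)(k+2)},\qquad D=(k+1)\,\Delta(k,2,\varepsilon).$$
It suffices to show that the partition has at most $D|P|$ bundles.

Suppose it has more. While some $f$ is a middle entry in at least one but fewer than $D$ bundles, delete those bundles. A nonempty collection survives. Let $B'$ and $P'$ be its sets of first and middle entries.

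In $M/P'$, each element of $B'$ lies in a circuit of size at most $k+1$ inside $B'$. So $B'$ has nullity at least $|B'|/(k+1)$ there. As $B'$ is independent in $M$, this gives $r(P')\ge|B'|/(k+1)$. Hence
$$\rho:=r(P'\cup B')\le(k+2)\,r(P').$$

Contract a set skew to $P'\cup B'$ to obtain a matroid $N$ of rank $\rho$. Let $\mathcal A$ be the indexed family formed by $\mathcal R(N)$ and the singletons of $B'$. Then $|\mathcal A|\le(c_k+1)\rho$.

Each $f\in P'$ lies in at least $D$ surviving triples $(b,f,v)$, with distinct $b$. For each of these, choose $Q\in\mathcal R(N)$ containing $G_v$. Then $\operatorname{cl}_N(Q+b)=\operatorname{cl}_N(Q+f)$. Since $B'$ is independent in $N$, each $Q$ is chosen at most $k+1$ times for this $f$. So $f$ is spanned by $\Delta(k,2,\varepsilon)$ disjoint pairs from $\mathcal A$. Lemma 7 gives $0<r(P')\le\varepsilon|\mathcal A|\le r(P')/2$, a contradiction. ∎

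**Proof of Theorem 5.** Let $g$ be the girth of $M$, let $B$ be a basis, and put $P=E(M)-B$. We must show that $g|P|=O(|E(M)|)$, so we may assume that $g>16kC$. Put $\delta=16kC/g$.

By Ramsey's theorem there is $m=m(k)$ such that every set of rank at most $k$ and size at least $m$ has a $U_{i,4k}$-restriction for some $0\le i\le k$.

Let $X\subseteq B$. By Theorem 4, $M/X$ is covered by at most $c_k|B-X|+1$ sets of rank at most $k$. So $P$ contains at least
$$\frac{|P|-m(c_k|B-X|+1)}{4k}$$
disjoint sets $Q$ with $(M/X)|Q\cong U_{i,4k}$ for some $i\le k$.

Such a set $Q$ contains a circuit of $M/X$ of size at most $k+1$. This circuit extends to a circuit of $M$ by adding at least $g-k-1\ge g/2$ elements $b\in X$. For each such $b$, the set $Q$ spans $b$ and has rank $i+1$ in $M/(X-b)$.

We claim that $Q$ contains a petal for $b$ in $M/(X-b)$. This is clear if $Q$ is round there. Otherwise $i\ge1$, and $Q$ has a subset $F$ of size at least $2k$ and rank at most $i$. Every $i$ elements of $Q$ are independent, so $F$ is uniform of rank $i$. It is round because $2k>2(i-1)$. Adding any $f\in Q$ outside the span of $F$ gives a petal.

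Write $\nu_X$ for $\nu$ computed in $M/X$. We have shown that
$$\sum_{b\in X}\nu_{X-b}(b)\ge\frac g{8k}\Big(|P|-m(c_k|B-X|+1)\Big).$$
Now put each element of $B$ into $X$ independently with probability $1-\delta$. By Lemma 10,
$$\mathbb E\sum_{b\in X}\nu_{X-b}(b)=\frac{1-\delta}\delta\;\mathbb E\sum_{b\in B-X}\nu_X(b)\le\frac{C|P|}\delta=\frac{g|P|}{16k}.$$
Comparing the two bounds gives $|P|\le2m(c_k\delta|B|+1)$. Hence $g|P|\le2m(16kCc_k|B|+g)=O(|E(M)|)$. ∎

**Proof of Theorem 2.** Suppose $M$ has rank $r>0$ and none of the five minors. By (A), both $M$ and $M^*$ lie in $\mathcal C_k$ for some $k=k(n)$. By Theorem 4, we can partition $E(M)$ into at most $c_kr$ parts of rank at most $k$. Let $E'$ be the union of one basis of each part. Then $E'$ spans $M$, and $|E'|\le kc_kr$.

By Theorem 5 applied to $(M|E')^*$, the matroid $M|E'$ has a cocircuit $D$ of size at most $ckc_k$. The hyperplane $\operatorname{cl}_M(E'-D)$ contains every part disjoint from $D$. Its complement is therefore a cocircuit of $M$ of rank at most $ck^2c_k$. ∎

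**Proof of Corollary 3.** (a) A nonspanning cocircuit $D$ of a vertically $k$-connected matroid satisfies $r(D)-1=r(D)+r(E-D)-r(M)\ge k-1$. So every cocircuit has rank at least $k$, and Theorem 2 applies.

(b) Suppose $M$ is nonempty and cosimple and has none of the four minors. The line $U_{2,t+2}$ is the bicircular matroid of $t+2$ parallel edges. So for large $n$, both $B(K_n)^*$ and $U_{n,2n}$ have a $U_{t,t+2}$-minor. By Theorem 2, $M^*$ has a cocircuit of bounded rank. Since $M^*$ is simple with no $U_{2,t+2}$-minor, (B) bounds the size of this cocircuit, which is a circuit of $M$. ∎

## 5. The quadratic bound

Fix $1\le a<b$ and $n\ge2$. Let $\mathcal U$ be the class of matroids with no $U_{a+1,b}$-minor and no rank-$n$ projective geometry minor. Constants in this section may depend on $a,b,n$. Put $\beta=\binom{b-1}a$. Write $\tau(X)$ for $\tau_a(M|X)$, and $\tau(X/Z)$ for $\tau_a((M/Z)|X)$.

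**Theorem 11.** *$\tau_a(M)=O(r(M)^2)$ for $M\in\mathcal U$.*

We associate a set $X_e$ with each element $e$. In a minimal counterexample, all these sets have large covering number. In a matroid with a spanning clique, every large independent set has an element $e$ for which $\tau(X_e)$ is linear. We reach a contradiction by contracting the first situation into the second.

### Cliques obtained by small contractions

A *$t$-model* is a pair $(Y,N)$ such that $Y$ is independent and $(M/Y)|N$ is a $t$-clique. Its *rank* is $r(Y\cup N)=|Y|+t$. It lies *in* $X$ if $Y\cup N\subseteq X$.

The matroid $M(K_{t+1})$ is a $t$-clique. Contracting the edges of a 3-cycle in $B(K_{t+3})$ also gives a $t$-clique restriction. So by Corollary 9, a set $X$ in a member of $\mathcal U$ contains a $t$-model whenever $\tau(X)/r(X)$ is large enough in terms of $t$.

**Lemma 12.** *For all $t\ge2$ and $0<\varepsilon<1$ there is $\alpha=\alpha(t,\varepsilon)$ with the following property. If $M\in\mathcal U$ and $\tau(X)>\alpha\,r(X)$, then $X$ contains a $t$-model of rank at most $\varepsilon\,r(X)$.*

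*Proof.* Put $\delta=\varepsilon/t^2$. By taking $\alpha$ large, we find an $R$-model $(Y,N)$ in $X$, where $R$ is specified below. Let $V$ be its frame. In $M/V$, the set $Y$ is independent and spans $N$. Choose a maximal set $S$ of edges of $N$ such that every circuit of $(M/V)|(Y\cup S)$ has more than $\delta|Y|$ elements in $Y$.

We first bound $|S|$ by a constant $w$ that does not depend on $R$. We may assume that $|S|>a$, so $Y\ne\emptyset$. Put
$$u=\big\lceil\delta^{-1}\ln\big((a+2)|S|^{a+1}\big)\big\rceil .$$
Form $Y_0$ from $a+1$ batches, each of $u$ independent uniform samples from $Y$.

For an $(a+1)$-subset $Q$ of $S$, the set $Y\cup Q$ has nullity $a+1$ in $M/V$. Delete the batches from it in turn. While a circuit remains, the next batch lowers the nullity except with probability at most $e^{-\delta u}$. By a union bound, we can choose $Y_0$ so that $(Y-Y_0)\cup Q$ is independent in $M/V$ for every such $Q$.

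In $M/(V\cup(Y-Y_0))$, the set $S$ then has rank at most $(a+1)u=O(\log|S|)$ and covering number at least $|S|/a$. By (C), the covering number is polynomially bounded on $\mathcal U$. So $|S|\le w$ for a constant $w$. Take $R\ge2(3w+t)/\varepsilon$.

By maximality of $S$, each edge $z$ of $N$ lies in $\operatorname{cl}(V\cup S\cup Y_z)$ for some $Y_z\subseteq Y$ with $|Y_z|\le\delta|Y|$. Let $V_S$ be the set of ends of edges in $S$. Choose a $t$-subclique $N'$ of $N$ whose frame avoids $V_S$. Let $Y'$ be the union of $S$, $V_S$ and the sets $Y_z$ for the edges $z$ of $N'$.

We have $Y'\subseteq\operatorname{cl}(Y\cup V_S)$. The set $V-V_S$ spans $N'$ in $M/Y'$, and it is independent even in the further contraction $M/(Y\cup V_S)$. So these two contractions agree on $N'$, and $N'$ is a $t$-clique in $M/Y'$. Replacing $Y'$ by a basis gives a $t$-model. Its rank is at most $3w+t+\binom t2\delta|Y|\le\varepsilon\,r(X)$, since $r(X)\ge R$. ∎

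**Lemma 13.** *For every $t\ge2$ there is $\mu$ with the following property. Let $M\in\mathcal U$, let $r(Z)=\rho\ge1$, and suppose $X$ contains no $t$-model of rank less than $\rho$. Then $\tau(X)\le\mu\,(\tau(X/Z)+\rho)$.*

*Proof.* Group the sets in an optimal cover of $X$ in $M/Z$, taking $\rho$ at a time. This covers $X$ by at most $\tau(X/Z)/\rho+1$ subsets of rank at most $(a+1)\rho$ in $M$. By Lemma 12, each has covering number at most $\alpha(t,\frac1{a+2})(a+1)\rho$. ∎

### The sets $X_e$

Call a set $F$ *thick* if, whenever three flats cover $F$, one of them contains $F$. Define
$$X_e=X_e(M)=\{f:\ \operatorname{cl}(F+e)=\operatorname{cl}(F+f)\text{ for some thick set }F\}.$$
Thickness is preserved by contraction, so $X_e(M)\subseteq X_e(M/Z)$ for every $Z$.

We use the weighted covers of Geelen and Nelson [8]. Put $d=\beta+9$. Let $\sigma(X)$ be the minimum of $\sum_G d^{r(G)}$ over all covers of the nonloops of $X$ by flats $G$.

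No member of an optimal cover is a union of fewer than $d$ sets of smaller rank. On the other hand, a flat of rank greater than $a$ is a union of at most $\beta$ smaller flats: contract it to rank $a+1$ and apply (B). So all members of an optimal cover have rank at most $a$, and
$$\tau(X)\le\sigma(X)\le d^a\tau(X).$$

**Lemma 14.** *If $e$ is a nonloop of $M\in\mathcal U$, then $\sigma(M)\le\sigma(M/e)+\sigma(X_e)$.*

*Proof.* The loops of $M/e$ lie in $X_e$. Let $G$ belong to an optimal cover of $M/e$ and have rank $i$ there. It suffices to show that $G-X_e$ has rank at most $i$ in $M$.

If $G$ is thick in $M$, then $G\subseteq X_e$. Otherwise $G$ is a union of three flats of $M$ of rank at most $i$. One of them, say $F$, is thick in $M$ and has rank $i$ in $M/e$. If not, $G$ would be a union of at most nine sets of rank less than $i$ in $M/e$. Now $\operatorname{cl}(F+f)=G=\operatorname{cl}(F+e)$ for all $f\in G-F$, so $G-X_e\subseteq F$. ∎

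**Lemma 15.** *There are constants $m_0$ and $C_0$ with the following property. If $M\in\mathcal U$ has a spanning clique restriction and $T$ is an independent $m_0$-set, then $\tau(X_e)\le C_0\,r(M)$ for some $e\in T$.*

*Proof.* Take $\ell$, $V$ and $\widehat M$ from (D), and put $m_0=3\ell+1$. Choose $U\subseteq V$ of size at most $2m_0$ that spans $T$ in $\widehat M$. Put $H=\operatorname{cl}_{\widehat M}(V-U)$ and $D=E(M)-H$.

The sets $T$ and $H$ are skew in $\widehat M$. Hence $r_M(T\cup H)\ge m_0+r_M(H)-3\ell>r_M(H)$. Choose $e\in T-\operatorname{cl}_M(H)$.

In $\widehat M/U$, each element of $D$ is spanned by at most one element of $V-U$. So $(\widehat M/U)|D$ is a direct sum of matroids of rank at most one. Its rank function differs from that of $M|D$ by at most $\ell'=\ell+2m_0$. The rank functions of corresponding minors therefore differ by at most $2\ell'$.

Suppose $M|D$ has a round minor of rank $R$. The corresponding minor of the direct sum is a union of two sets of rank at most $R/2+\ell'+1$. One of these sets spans the round minor, so $R\le R/2+3\ell'+1$. Thus $M|D\in\mathcal C_k$, where $k=6\ell'+2$.

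From here on we work in $M$. Let $f\in X_e\cap H$, witnessed by a thick set $F$. Since $e\in\operatorname{cl}(F+f)$, we have $F\not\subseteq\operatorname{cl}(H)$. By thickness, $F-\operatorname{cl}(H)$ is a round subset of $D$, and it spans $F$. So $f\in\operatorname{cl}(Q+e)$ for some $Q\in\mathcal R(M|D)$.

The flats $\operatorname{cl}(Q+e)$ also cover the nonloops of $D$. By Theorem 4, the nonloops of $X_e$ are thus covered by at most $c_kr(M)$ sets of rank at most $k+1$. Now apply (B). ∎

### Proof of Theorem 11

Put $m=m_0+a$. Choose $t\ge2$ so large that, with $s=m+1+mt$,
$$\binom t2\Big/\binom{4a}2>C_0\,s.\tag{2}$$

Suppose the theorem is false. For each positive integer $c$, choose $M\in\mathcal U$ of least rank $r$ with $\sigma(M)>cr^2$. We let $c\to\infty$ with $m,t,s$ fixed; all sets chosen below depend on $c$. Call $X$ *dense in $M/Z$* if $\tau(X/Z)/r\to\infty$. By minimality and Lemma 14, $\sigma(X_e)>cr$ for every nonloop $e$. So all these sets $X_e$ are dense in $M$.

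**Connectivity.** If $M$ is round, put $\kappa=r$ and $D=E(M)$. Otherwise choose proper flats $A,A'$ covering $M$, with $r(A')\le r(A)$, that minimise
$$\kappa=r(A)+r(A')-r,$$
and put $D=E(M)-A$. We claim that in both cases
$$r(D)\to\infty\qquad\text{and}\qquad r(X_e)\le2\kappa\ \text{ for all }e\in D.\tag{3}$$

By minimality $\sigma(D)>cr$, so the first assertion follows from (B). The second is trivial if $M$ is round. Otherwise minimality gives $r^2<r(A)^2+r(A')^2$. Writing $x=r-r(A)$, we get $r(A')^2>2x\,r(A)\ge2x\,r(A')$. Hence $\kappa=r(A')-x>r(A')/2$.

It remains to see that $X_e\subseteq A'$ for $e\in D$. A thick set $F$ witnessing $f\in X_e$ lies in $A'$ or in $A$. In the first case, $f\in\operatorname{cl}(F+e)\subseteq A'$. In the second, $f\notin A$, because $e\in\operatorname{cl}(F+f)$. This proves (3).

**Cliques inside the sets $X_e$.** Choose an independent set $T=\{e_1,\dots,e_{m+1}\}\subseteq D$, and put $Z_0=T$. By (B), every $X_{e_l}$ is dense in $M/Z_0$.

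For $i=1,\dots,m$, suppose that $X_{e_i},\dots,X_{e_{m+1}}$ are dense in $M/Z_{i-1}$. Among all $t$-models of $M/Z_{i-1}$ that lie in one of these sets, choose $(Y_i,N_i)$ of least rank. Relabel so that it lies in $X_{e_i}$, and put $Z_i=Z_{i-1}\cup Y_i\cup N_i$. By Lemma 12 and (3), this model has rank $o(\kappa)$; in particular $\kappa\to\infty$. By Lemma 13, the remaining sets are dense in $M/Z_i$, so the construction continues.

Put $M_1=M/(Y_1\cup\dots\cup Y_m)$ and $S=T\cup N_1\cup\dots\cup N_m$. The sets $T$, the $Y_i$ and the frames of the $N_i$ together form an independent set of $M$. So in $M_1$:

- $T$ is independent and $S$ has rank $s$;
- $N_i$ becomes a $t$-clique on contracting $T\cup N_1\cup\dots\cup N_{i-1}$;
- $X_{e_{m+1}}$ is dense.

**A larger clique.** We use a pigeonhole argument from [12]. Let $B$ be a basis of $M_1/S$. The matroid $M_1/B$ has rank $s$, so it is covered by at most $\beta^s$ sets of rank at most $a$. As $|S|$ is bounded, some $X\subseteq X_{e_{m+1}}-S$ is dense in $M_1$ and has $r_{M_1}(X/B)\le a$.

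By Lemma 12 and (3), $X$ contains an $s$-model $(Y_0,N_0)$ of $M_1$ of rank $o(\kappa)$. Put $M_2=M_1/Y_0$. Since $B$ is skew to $S$ in $M_1$, every $S'\subseteq S$ satisfies
$$r_{M_2}(S')\ge r_{M_1}\big(S'/(B\cup X)\big)\ge r_{M_1}(S')-a.$$

This has two consequences. First, $\{e_1,\dots,e_m\}$ contains an $m_0$-set $T'$ that is independent in $M_2$. Second, a set of edges of $N_i$ with rank at most $a$ in $M_2$ has rank at most $2a$ in the $t$-clique. Such a set has at most $4a$ ends in total. Hence
$$\tau_a(M_2|N_i)\ge\binom t2\Big/\binom{4a}2\qquad(1\le i\le m).\tag{4}$$

**Linking.** We have $M_2=M/Y$ for a set $Y$ of rank $o(\kappa)$. Consider a partition $(A_1,A_2)$ of the ground set with $S\subseteq A_1$ and $N_0\subseteq A_2$, and put
$$\lambda=r_{M_2}(A_1)+r_{M_2}(A_2)-r(M_2).$$
If one part spans $M_2$, then $\lambda$ is the rank of the other part, so $\lambda\ge r_{M_2}(S)$. Otherwise the closures of the parts in $M_2$ are proper flats of $M$ that cover $M$. Then $\lambda\ge\kappa-r_M(Y)\ge s\ge r_{M_2}(S)$ for large $c$.

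By (E), $M_2$ has a minor of rank $s$ that preserves the restrictions to $S$ and to $N_0$. Every minor is a spanning restriction of a contraction. So $M$ has a contraction $M_3$ of rank $s$ in which $N_0$ is a spanning clique and $M_3|S=M_2|S$.

Apply Lemma 15 to $M_3$ and $T'$. It gives $i\le m$ such that $X_{e_i}(M_3)$ has covering number at most $C_0s$ in $M_3$. But $N_i\subseteq X_{e_i}(M)\subseteq X_{e_i}(M_3)$. This contradicts (2) and (4). ∎

### Proof of Theorem 1

Suppose outcomes 3 and 4 fail. Then $\mathcal M$ excludes some $U_{a+1,b}$, and by (C), $\tau_a$ is polynomially bounded on $\mathcal M$. A rank-$n$ projective geometry has $\tau_a\ge2^{n-a}$, so for large $n$ none lies in $\mathcal M$. Theorem 11 gives $\tau_a(M)=O(r(M)^2)$ on $\mathcal M$.

If $\mathcal M$ contains all graphic matroids or all bicircular matroids, then outcome 2 holds. Otherwise $\mathcal M$ excludes both $M(K_n)$ and $B(K_n)$ for large $n$, and Corollary 9 gives outcome 1. ∎

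## References

1. J. Davies, M. Hatzel, K. Knauer, R. McCarty and T. Ueckerdt, *Girth in GF(q)-representable matroids*, arXiv:2504.21797.
2. J. Geelen, *Some open problems on excluding a uniform matroid*, Adv. in Appl. Math. 41 (2008), 628–637.
3. J. Geelen, B. Gerards and G. Whittle, *Excluding a planar graph from GF(q)-representable matroids*, J. Combin. Theory Ser. B 97 (2007), 971–998.
4. J. Geelen, B. Gerards and G. Whittle, *The highly connected matroids in minor-closed classes*, Ann. Comb. 19 (2015); arXiv:1312.5012.
5. J. Geelen and K. Kabell, *The Erdős–Pósa property for matroid circuits*, J. Combin. Theory Ser. B 99 (2009), 407–419.
6. J. Geelen and K. Kabell, *Projective geometries in dense matroids*, J. Combin. Theory Ser. B 99 (2009), 1–8.
7. J. Geelen, J. P. S. Kung and G. Whittle, *Growth rates of minor-closed classes of matroids*, J. Combin. Theory Ser. B 99 (2009), 420–427.
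8. J. Geelen and P. Nelson, *Projective geometries in exponentially dense matroids. I*, J. Combin. Theory Ser. B 113 (2015); arXiv:1209.1496.
9. J. Geelen and P. Nelson, *The structure of matroids with a spanning clique or projective geometry*, J. Combin. Theory Ser. B 127 (2017); arXiv:1602.05132.
10. J. Geelen and G. Whittle, *Cliques in dense GF(q)-representable matroids*, J. Combin. Theory Ser. B 87 (2003), 264–269.
11. D. Haussler, *Sphere packing numbers for subsets of the Boolean n-cube with bounded Vapnik–Chervonenkis dimension*, J. Combin. Theory Ser. A 69 (1995), 217–232.
12. P. Nelson, *Projective geometries in exponentially dense matroids. II*, J. Combin. Theory Ser. B 113 (2015); arXiv:1306.0244.
13. J. Oxley, *Matroid Theory*, second edition, Oxford University Press, 2011.
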